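\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\e}{\varepsilon}

\title[Wandering intervals of contracting Lorenz maps]
{On the wandering intervals of contracting Lorenz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are non-flat contracting Lorenz maps with a wandering interval and no Cherry attractor, which disproves a conjecture of Martens and de Melo. They can be taken piecewise quadratic, and either infinitely renormalizable or with a chaotic Cantor attractor. The method also gives Denjoy counterexamples of the form $x\mapsto x^2+t \pmod 1$ and has an application to contracting Lorenz flows.
\end{abstract}

\maketitle

\section{Introduction}

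\noindent
An interval is called {\em wandering} for a one-dimensional map if its iterates are pairwise disjoint and do not approach a periodic orbit. There are no such intervals for piecewise $C^2$ circle homeomorphisms with derivative bounded away from zero (Denjoy's theorem, see \cite{he}), nor for smooth maps with non-flat critical points \cite{y}, \cite{ms}, \cite{sv}. They do appear once flat points are allowed \cite{ha}, \cite{pa}.

The {\em Lorenz maps}, which describe the returns of a flow near a saddle singularity, have another classical source of wandering intervals. If the return map to an interval around the discontinuity is injective, is not onto and has irrational rotation number, then the gap between its two images wanders towards a {\em Cherry attractor}. Martens and de Melo \cite{mm} conjectured that a non-flat Lorenz map with a wandering interval always has a Cherry attractor. Berry and Mestel \cite{bem} had proved this for branches of bounded nonlinearity, hence without critical points. In the contracting case, Martens and Winckler \cite{mw} excluded wandering intervals for a class of infinitely renormalizable maps with a priori bounds. The general theory \cite{ks}, \cite{b}, \cite{bpp} has had to allow for them. In particular, Brand\~ao's list of topological attractors \cite{b} includes a chaotic Cantor set, which can occur only if the conjecture fails.

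For flows, the question is whether the basins of the singularities and of the hyperbolic attractors are dense. Bautista and Morales \cite{bm} proved that they are for every sectional-Anosov flow of a compact $3$-manifold. The contracting Lorenz flows \cite{act}, \cite{r} lie outside that class.

In this paper we disprove the conjecture within the standard family of contracting Lorenz maps, for every choice of the critical exponents. We obtain both non-renormalizable examples, which realize the chaotic Cantor attractor, and infinitely renormalizable ones. We know of no earlier counterexample. The same argument shows that Denjoy's theorem fails for piecewise polynomial circle homeomorphisms. The exact statements follow.

A {\em non-flat contracting Lorenz map} is a map $f:[-1,1]\setminus\{0\}\to[-1,1]$ which fixes $\pm1$, is $C^2$ with positive derivative, and has the form $f(0^-)-|\phi_-(x)|^\alpha$ just to the left of $0$ and $f(0^+)+|\phi_+(x)|^\beta$ just to the right. Here $\alpha,\beta>1$ and $\phi_\pm$ are local $C^2$ diffeomorphisms fixing $0$. We fix any $\alpha,\beta>1$ and consider the {\em standard family}
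$$
f_{u,v}(x)=\begin{cases}u-(1+u)|x|^\alpha,&x<0,\\ -v+(1+v)x^\beta,&x>0,\end{cases}
\qquad -1<u,v\leq1.
$$
We write $\omega(x)$ for the omega-limit set of $x$ and $Cl(A)$ for the closure of $A$. The set $W^s(0)$ consists of $0$ and all its iterated preimages.

\begin{defi}
A nondegenerate compact interval $J$ is {\em wandering} if the intervals $f^n(J)$, $n\geq0$, avoid $0$ and are pairwise disjoint, and $\omega(x)$ is infinite for every $x\in J$.
\end{defi}

The last condition also rules out convergence to a one-sided periodic orbit through $0$.

\begin{defi}
Let $p<0<r$, and suppose that the first return map to $[p,r]$ consists of one continuous iterate of $f$ on $[p,0)$ and one on $(0,r]$. If it fixes $p$ and $r$, and $[p,r]\neq[-1,1]$, we call $[p,r]$ a {\em renormalization interval}. If instead it is injective on $(p,r)\setminus\{0\}$ with irrational rotation number, we say that $f$ has a {\em Cherry attractor}.
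\end{defi}

The only property of Cherry attractors that we use is that they leave a neighborhood of $0$ free of periodic points. Our main result is the following.

\begin{theorem}
\label{thA}
There are uncountably many $u\in(0,1)$, accumulating at $1$, such that $f=f_{u,1}$ has a wandering interval and the following properties.
\begin{enumerate}
\item All periodic orbits are repelling, and periodic points accumulate at $0$. There is no Cherry attractor and no renormalization interval.
\item $W^s(0)$ is nowhere dense, and there is a Cantor set $\Lambda$ such that $\omega(x)=\Lambda$ for every $x\notin Cl(W^s(0))$.
\item $\Lambda$ contains a dense orbit, a dense set of periodic points and a horseshoe.
\end{enumerate}
\end{theorem}

For $\alpha=\beta=2$ both branches are quadratic polynomials. The conjecture also fails for the maps studied in renormalization theory.

\begin{theorem}
\label{thB}
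There are $u,v\in(0,1)$ such that $f_{u,v}$ has a wandering interval and a nested sequence of renormalization intervals shrinking to $0$. In particular, $f_{u,v}$ is infinitely renormalizable and has no Cherry attractor.
\end{theorem}

Yoccoz's extension of Denjoy's theorem \cite{y} requires each critical point to have the same order on both sides; see \cite{kvs} for a discussion of wandering intervals under asymmetry. Palmisano's example \cite{pa} has a point which is critical on one side only, but it is flat there. The next result shows that flatness is not needed.

\begin{theorem}
\label{thC}
For every $\alpha>1$ there are uncountably many $t$ for which the circle homeomorphism $x\mapsto x^\alpha+t\pmod 1$, $0\leq x<1$, has irrational rotation number and a wandering interval. The rotation numbers of these maps are dense in the circle.
\end{theorem}

We do not treat circle maps with two different one-sided orders both larger than one.

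To state the consequence for flows, recall that a {\em geometric contracting Lorenz flow over $f$} is a smooth three-dimensional flow with a saddle singularity $\sigma$ and a cross section $\Sigma=[-1,1]^2$ of the following kind. The segment $\{x=0\}$ lies in $W^s(\sigma)$, and the rest of $\Sigma$ returns by a map $(x,y)\mapsto(f(x),h(x,y))$ which contracts the vertical segments. The usual construction \cite{act}, \cite{r}, a linear saddle followed by affine gluing maps, gives such a flow over $f_{u,v}$ when $\alpha=\beta$.

\begin{corollary}
\label{coro}
Consider a geometric contracting Lorenz flow over a map from Theorem \ref{thA}. The unstable manifold of every periodic orbit through $\Sigma$ intersects $W^s(\sigma)$. However, the basins of $\sigma$ and of the hyperbolic attractors together meet $\Sigma$ in a nowhere dense set.
\end{corollary}

For sectional-Anosov flows, by contrast, the first property forces the basin of the singularities to be dense \cite{ams}.

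One step of the proofs resembles the {\em intersection numbers} of Bautista and Morales \cite{bm}. An intersection number is a constant $\delta$ such that the unstable manifold of a periodic orbit meets the stable manifold of a singularity as soon as it comes $\delta$-close to the singularities. The Inclination Lemma then passes this intersection on to nearby orbits. In \cite{bm} the idea is applied in phase space, to show that intervals get cut. Our systems are not sectional-hyperbolic, but they satisfy analogous statements (Lemmas \ref{number} and \ref{incl}). We apply these in parameter space, to the orbit of $0^-$: when a homoclinic loop is opened by an amount $\e$, that orbit follows an unstable manifold back to the singularity and closes a longer loop.

The new point is Lemma \ref{main}. The expansion, of order $1/\e$, gained near the periodic orbit is cancelled on the way back up to a power of $\log(1/\e)$. So an interval with disjoint iterates in the basin of the old loop has the same property for the new one. We then repeat the step indefinitely. Building a wandering interval by successive small perturbations is the scheme of Hall \cite{ha}; here only the parameters change.

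\section{Preliminaries}

\noindent
This section contains the perturbation lemmas common to the three theorems. By a {\em map} we mean either some $f_{u,v}$ or one of the circle homeomorphisms
\begin{equation}
\label{circle}
f_t(x)=t-|x|^\alpha \pmod 1,\qquad -1\leq x\leq 0.
\end{equation}
The change $x\mapsto -x$, $t\mapsto-t$ turns these into the maps of Theorem \ref{thC}. On the circle we use the real coordinate around $0$. A {\em family} $(f_t)$ is a real analytic arc of maps of one of the two kinds. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

We say that $f^n$ is {\em regular} on a set $I$ if $0\notin f^i(I)$ for $0\leq i<n$. If $I$ is an interval, then $f^n|I$ is an increasing analytic diffeomorphism. If $I$ is compact, regularity persists for nearby parameters, and $f^n|I$ depends analytically on them. We put $f^n(0^\pm)=f^{n-1}(f(0^\pm))$.

All branches have negative Schwarzian derivative. Thus the {\em minimum principle} \cite[Chapter II.6]{ms} applies: if $f^n$ is regular on $[x,z]$ and $x<y<z$, then $Df^n(y)>\min\{Df^n(x),Df^n(z)\}$.

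\begin{defi}
A map $f$ has a {\em loop} of period $q$ if $f^{q-1}$ is regular at $f(0^-)$ and $f^q(0^-)=0$. A family with $f_{t_0}=f$ {\em unfolds} the loop if
$$
\e(t)=f_t^q(0^-)
$$
changes sign at $t_0$. The loop {\em traps} a nondegenerate compact interval $J$ if there are $N\geq 0$ and $0<b<a$ such that
\begin{enumerate}
\item $f^N$ is regular on $J$ and $f^N(J)=[-a,-b]$;
\item $f^q$ is regular on $[-a,0)$ and $f^q(x)>x$ there;
\item $f^q(-a)>-b$.
\end{enumerate}
\end{defi}

Let $f=f_{t_0}$ have a loop of period $q$. For small $\delta>0$ and all parameters $t$ near $t_0$ (in the whole parameter space), $f_t^q$ is regular on $[-\delta,0)$ and
$$
f_t^q(-r)=\e(t)-\psi_t(r),\qquad 0<r\leq\delta.
$$
Here $\psi_t(r)$ is an analytic function of $t$ and $r^\alpha$ with a simple zero at $r^\alpha=0$. After decreasing $\delta$, there is therefore $C>1$ such that
\begin{equation}
\label{psi}
C^{-1}r^\alpha\leq\psi_t(r)\leq Cr^\alpha\leq \frac r2,
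\qquad
\frac{1+\alpha}{2}\leq\frac{r\psi_t'(r)}{\psi_t(r)}\leq2\alpha.
\end{equation}
We write $\psi=\psi_{t_0}$. Every loop traps some interval, for instance $[-a,-b]$ with $\psi(a)<b<a<\delta$.

\begin{lemma}
\label{trap}
If a loop of $f$ traps $J$, then the iterates of $J$ avoid $0$ and are pairwise disjoint. In the definition, $N$ can be taken arbitrarily large and $a$ arbitrarily small. For every map close to $f$ with a loop of the same period, that loop also traps $J$.
\end{lemma}

\begin{proof}
The increasing map $f^q$ sends $[-a,0)$ into itself and has no fixed point there. So the intervals $f^{N+iq}(J)$ tend to $0$, each lies strictly to the left of the next, and each can replace $[-a,-b]$.

For large $i$ the intervals $f^{N+iq+l}(J)$, $0\leq l<q$, are close to the $q$ distinct points $0,f(0^-),\dots,f^{q-1}(0^-)$. As $f^l$ is injective on $[-a,0)$, all sufficiently high iterates of $J$ are pairwise disjoint. Two intersecting iterates would have intersecting images forever, so all the iterates are disjoint.

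For the last assertion take $a<\delta$. Conditions (1) and (3) are open, and (2) follows from \eqref{psi} when $\e(t)=0$.
\end{proof}

We now define constants named after the intersection numbers of \cite{bm}, which they resemble. Once a loop is opened with $\e>0$, the interval $[-\delta,0)$ contains points of $W^s(0)$. What we need is that a branch which enters this interval crosses all of it.

\begin{defi}
\label{defnumber}
An {\em intersection number} of a map $f$ with a loop is a number $\delta\in(0,1)$, as in \eqref{psi}, with the following property. If $f^n$ is regular at $w$ and $f^n(w)\in[-\delta,0)$, then $f^n$ maps some interval $I\ni w$ regularly onto $[-\delta,0)$.
\end{defi}

\begin{lemma}
\label{number}
Let $f$ have a loop. In the Lorenz case assume also that $f(0^+)$ is eventually periodic and its orbit avoids $0$. Then every sufficiently small $\delta$ is an intersection number.
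\end{lemma}

\begin{proof}
The orbits of $0^+$ and $0^-$ are finite, so for small $\delta$ neither meets $[-\delta,0)$. The case $n=0$ is trivial. For $n\geq1$ take the largest interval containing $w$ on which $f^n$ is regular. Each of its ends is $\pm1$ or reaches $0$ in fewer than $n$ steps. Hence each end of its image is $\pm1$ or lies on one of the two orbits. This image meets $[-\delta,0)$ and has no end there, so it contains $[-\delta,0)$.
\end{proof}

From now on intersection numbers are taken as in this proof. We use them in two situations, in each of which a repelling point carries the orbits away from the right of $0$.

\begin{defi}
A family unfolding a loop of period $q$ at $t_0$ is {\em admissible} in either of the following cases.
\begin{itemize}
\item[(L)] It consists of Lorenz maps, and there are $s,k\geq1$ such that, for all $t$ near $t_0$, the orbit of $f_t(0^+)$ avoids $0$ and $p(t)=f_t^s(0^+)$ is a fixed point of $F_t=f_t^k$ with multiplier $\mu(t)>1$.
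\item[(C)] It is the family \eqref{circle}.
\end{itemize}
\end{defi}

In case (L), put $p=p(t_0)$ and let $W^u_+(p)$ be the largest open interval with left end $p$ on which $F_{t_0}$ is regular and $F_{t_0}(x)>x$.

In case (C), put $p=0$ and let $W^u_+(p)$ be the open arc from $0$ to the next point of its orbit in the circular order. On this arc $f^q$ is regular and fixes both ends. It is strictly concave, being a composition of increasing strictly concave maps. So $f^q(x)>x$ on the arc and $Df^q(0^+)>1$. Let $F_t$ be the analytic continuation across $0$ of the restriction of $f_t^q$ to a right neighborhood of $0$. It has a fixed point $p(t)$ near $0$ with multiplier $\mu(t)>1$. Since $F_t(0)=\e(t)$, the mean value theorem gives
\begin{equation}
\label{virtual}
-p(t)\asymp\e(t)\qquad\mbox{when }\e(t)>0.
\end{equation}

In both cases, suppose that the orbit of some $w\in W^u_+(p)$ enters $[-\delta,0)$, where $\delta$ is an intersection number. We call the corresponding interval $I$ of Definition \ref{defnumber} an {\em exit}. The following quantitative form of the Inclination Lemma pulls an exit back to the right of $0$.

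\begin{lemma}
\label{incl}
Consider an admissible family with an exit $I$, and a compact interval $D\subset(-\delta,0)$. There are $c,\chi>0$ and integers $n_m$ with the following property. For $m$ large and $t$ near $t_0$ with $\e(t)>0$, there are increasing maps $S_{m,t}:D\to\mathbb R$, analytic in $(t,z)$, such that
\begin{itemize}
\item[(a)] if $S_{m,t}(z)>0$, then $f_t^{n_m}$ is regular at this point and sends it to $z$, along an orbit segment which visits $I$;
\item[(b)] $S'_{m,t}\geq c\,S_{m,t}$;
\item[(c)] if $m\to\infty$, $t\to t_0$ and $m^{-1}\log(1/\e(t))\to\xi\neq\chi$, then eventually $S_{m,t}-\e(t)$ has the sign of $\xi-\chi$ throughout $D$.
\end{itemize}
\end{lemma}

\begin{proof}
The orbit of any point of $I$ accumulates at $0$ without meeting it. Each end of $W^u_+(p)$ is periodic or belongs to $W^s(0)$. Hence $I\subset W^u_+(p)$.

Choose a small interval $V$ around $p$ which the local inverses $h_t=F_t^{-1}$ contract uniformly into itself. Pull a compact neighborhood of $D$ in $(-\delta,0)$ back to $I$, and then back by iterates of $F_{t_0}$ into $V\cap W^u_+(p)$. For $t$ near $t_0$ this inverse branch continues to a map $G_t:D\to V$. Its image lies to the right of $p(t)$, at a distance bounded below, and the orbits from $G_t(D)$ to $D$ visit $I$. The iterates of $h_t$ have uniformly bounded distortion, so
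\begin{equation}
\label{dist}
h_t^m(G_t(z))-p(t)\asymp(h_t^m\circ G_t)'(z)\asymp\mu(t)^{-m}.
\end{equation}

In case (L) let $R_t$ be the restriction of $f_t^s$ to a small right neighborhood of $0$. It is regular, with $R_t(x)-p(t)\asymp x^\beta$ and $R_t'(x)\asymp x^{\beta-1}$. Put $S_{m,t}=R_t^{-1}\circ h_t^m\circ G_t$. Then (a) holds, and \eqref{dist} gives $S_{m,t}\asymp S'_{m,t}\asymp\mu(t)^{-m/\beta}$. This implies (b), and (c) with $\chi=\beta^{-1}\log\mu(t_0)$.

In case (C) put $S_{m,t}=h_t^m\circ G_t$. If $S_{m,t}(z)>0$, then all the points $h_t^i(G_t(z))$, $0\leq i\leq m$, are positive. At such points $F_t$ is the regular iterate $f_t^q$, which gives (a). Property (b) follows from \eqref{dist} because $p(t)<0$. Finally, $S_{m,t}-p(t)\asymp\mu(t)^{-m}$, while $\e(t)-p(t)\asymp\e(t)$ by \eqref{virtual}. So (c) holds with $\chi=\log\mu(t_0)$.
\end{proof}

The next lemma is the inductive step of all our constructions.

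\begin{lemma}
\label{main}
Consider an admissible family with an exit $I$, and suppose that its loop at $t_0$, of period $q$, traps $J$. Then there are parameters $t_1$ arbitrarily close to $t_0$, with $\e(t_1)>0$, at which the family unfolds a loop of period $q'>q$ that visits $I$ and traps $J$.
\end{lemma}

\begin{proof}
{\em Step 1: the size of the opening.} Put $K=\log(2C)$. By \eqref{psi} the B\"ottcher function
$$
\tau(r)=\lim_{i\to\infty}\alpha^{-i}\log\frac1{\psi^i(r)},\qquad 0<r\leq\delta,
$$
exists and satisfies $\tau\circ\psi=\alpha\tau$ and $|\tau(r)-\log(1/r)|\leq K/(\alpha-1)$. In particular $\tau>0$. It is strictly decreasing. Indeed, if $r<r'$, then \eqref{psi} gives $\log(\psi^i(r')/\psi^i(r))\to\infty$, so $\tau(\psi^i(r))>\tau(\psi^i(r'))$ for large $i$.

By Lemma \ref{trap} we can assume $f^N(J)=[-a,-b]$ with $\psi(a)<b<a<\delta$. Then $A=\tau(a)$ and $B=\tau(b)$ satisfy $A<B<\alpha A$. Fix $\theta_1,\theta,\theta_2$ and $\kappa>0$ with
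$$
B<\theta_1<\theta<\theta_2<(1+\kappa)\theta_2<\alpha A.
$$
The analytic function $\e$ is positive and monotone on one side of $t_0$. For large $j$ let $T_j$ be the compact interval on that side where
$$
\theta_1\alpha^j\leq\log(1/\e(t))\leq\theta_2\alpha^j.
$$
These intervals tend to $t_0$. In what follows $j$ is large, $t\in T_j$ and $\e=\e(t)$, and all estimates are uniform in $t$.

\smallskip
{\em Step 2: the orbit of $J$.} Write $f_t^N(J)=[-a_0,-b_0]$ and define $a_{i+1}=\psi_t(a_i)-\e$ and $b_{i+1}=\psi_t(b_i)-\e$. We claim that
\begin{equation}
\label{orbit}
a_i>b_i\geq\e\quad(0\leq i\leq j),\qquad \log(1/a_j)=(A+o(1))\alpha^j.
\end{equation}
Let $(r,r_i)$ stand for $(a,a_i)$ or $(b,b_i)$, and put $e_i=\alpha^{-i}\log(1/r_i)$. If $\psi_t(r_i)\geq2\e$, then $\e\leq\psi_t(r_i)/2\leq r_{i+1}\leq\psi_t(r_i)$, and so
\begin{equation}
\label{incr}
|e_{i+1}-e_i|\leq K\alpha^{-i-1}.
\end{equation}
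Given $\eta>0$ with $B+3\eta<\theta_1$, fix $i_0$ such that $K\alpha^{-i_0}/(\alpha-1)<\eta$. By continuity in $t$, for large $j$ we have $r_0,\dots,r_{i_0}\geq\e$ and $|e_{i_0}-\tau(r)|<2\eta$. Suppose that $i_0\leq i<j$ and that \eqref{incr} holds for the indices $i_0,\dots,i-1$. Then $|e_i-\tau(r)|<3\eta$, whence
$$
\log(1/\psi_t(r_i))\leq(B+3\eta)\alpha^j+K\leq\theta_1\alpha^j-\log2.
$$
Thus $\psi_t(r_i)\geq2\e$, and \eqref{incr} holds for $i$ too. As $\eta$ is arbitrary, the claim follows.

Therefore $f_t^{N+jq}$ maps $J$ regularly onto $[-a_j,-b_j]$. By \eqref{orbit} and the choice of $\kappa$,
\begin{equation}
\label{small}
\psi_t(a_j)\leq\e^{1+\kappa}.
\end{equation}

\smallskip
{\em Step 3: closing a new loop.} Put $\rho_j=0$ and define $\rho_{j-1},\dots,\rho_0$ by
$$
\psi_t(\rho_i)=\rho_{i+1}+\e.
$$
Downward induction shows that they exist and that $\rho_i<b_i$. They depend analytically on $t$. From $C\rho_{j-1}^\alpha\geq\e$ and $C\rho_i^\alpha\geq\rho_{i+1}$ we get
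$$
\log(1/\rho_0)\leq\alpha^{-j}\log(1/\e)+\frac K{\alpha-1}\leq\theta_2+\frac K{\alpha-1}.
$$
So $\rho_0\geq d$ for some $d>0$ independent of $j$. The point $z(t)=-\rho_0$ belongs to $D=[-a,-d]$, lies at distance at least $(a-b)/2$ from $-a$, and is sent regularly to $0$ by $f_t^{jq}$.

Apply Lemma \ref{incl} to $D$, with $m=\lfloor\theta\alpha^j/\chi\rfloor$. By (c), the analytic function $\e(t)-S_{m,t}(z(t))$ has opposite signs at the ends of $T_j$. Hence it changes sign at some $t_1\in T_j$. By (a), the map $f_{t_1}$ has the loop
\begin{equation}
\label{itin}
0^-\xrightarrow{\ q\ }\e\xrightarrow{\ n_m\ }z\xrightarrow{\ jq\ }0
\end{equation}
of period $q'=q+n_m+jq$, and this loop visits $I$. Near $t_1$ the function $f_t^{q'}(0^-)$ has the sign of $\e(t)-S_{m,t}(z(t))$, since all branches increase. So the family unfolds the new loop.

\smallskip
{\em Step 4: the new loop traps $J$.} Let $t=t_1$ and $0<r\leq a_j$. By (b) we have $S'_{m,t}\geq c\e/2$ wherever $S_{m,t}\geq\e/2$. Together with \eqref{small}, this gives $y\in D$ such that
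$$
S_{m,t}(y)=\e-\psi_t(r)=f_t^q(-r)>0,\qquad 0<z-y\leq\frac{2\psi_t(r)}{c\e}.
$$
Put $\sigma_0=-y$ and $\sigma_{i+1}=\psi_t(\sigma_i)-\e$. Then $\rho_i<\sigma_i<\delta$ for $0\leq i\leq j$. By (a), $f_t^{q'}$ is regular at $-r$ and $f_t^{q'}(-r)=-\sigma_j$.

For $i<j$ let $\ell_i=\log(\sigma_i/\rho_i)$. We have $\ell_0\leq2\psi_t(r)/(cd\e)$ and, by \eqref{psi},
\begin{equation}
\label{ratio}
\sigma_{i+1}-\rho_{i+1}=\psi_t(\sigma_i)-\psi_t(\rho_i)\leq(e^{2\alpha\ell_i}-1)(\rho_{i+1}+\e).
\end{equation}
If $i+1<j$, then $\rho_{i+1}\geq\psi_t(\rho_{i+1})\geq\e$. In that case \eqref{ratio} yields
$$
e^{\ell_{i+1}}\leq2e^{2\alpha\ell_i}-1\leq e^{4\alpha\ell_i}.
$$
Consequently $\ell_{j-1}\leq(4\alpha)^{j-1}\ell_0$. This is $O((4\alpha)^j\e^\kappa)$ by \eqref{small}, and it tends to $0$ because $\e\leq\exp(-\theta_1\alpha^j)$. Now \eqref{ratio} with $i=j-1$ gives
\begin{equation}
\label{key}
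0<-f_t^{q'}(-r)\leq C'(4\alpha)^j\psi_t(r),\qquad 0<r\leq a_j,
\end{equation}
with $C'$ independent of $j$ and $r$.

By \eqref{orbit} we have $(4\alpha)^ja_j^{\alpha-1}\to0$, so the right side of \eqref{key} is less than $r$. This is condition (2) for the interval $[-a_j,-b_j]$. For $r=a_j$ the right side is at most $C'(4\alpha)^j\e^{1+\kappa}<\e\leq b_j$, which is condition (3). Condition (1) was obtained in Step 2.
\end{proof}

Our examples are limits of parameters $P_1,P_2,\dots$, where $P_{n+1}$ can be chosen as close to $P_n$ as we wish. Along with $P_n$ we choose a closed ball $U_n$ of parameters centered at $P_n$, of radius less than $1/n$ and contained in the interior of $U_{n-1}$. The limit $P$ is the common point of these balls. To {\em keep} an open property of $P_n$ means to take $U_n$ so small that the property holds on $U_n$, and hence at $P$.

\begin{lemma}
\label{limit}
Suppose that each $f_{P_n}$ has a loop of period $q_n$ trapping $J$, that $q_{n+1}>q_n$, and that $0<f_{P_{n+1}}^{q_n}(0^-)<1/n$. If the balls $U_n$ are small enough, then $J$ is a wandering interval of $f_P$, and the orbit of $f_P(0^-)$ accumulates at $0$ without meeting it.
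\end{lemma}

\begin{proof}
By Lemma \ref{trap} there is $N_n\geq n$ such that, at $P_n$, the intervals $f^i(J)$, $0\leq i\leq N_n$, are pairwise disjoint and avoid $0$, and $f^{N_n}(J)\subset(-1/n,0)$. Keep these properties. Keep also the regularity of $f^{q_n-1}$ at $f(0^-)$ and, for $n\geq2$, the inequalities $0<f^{q_{n-1}}(0^-)<1/(n-1)$.

At $P$ the iterates of $J$ are pairwise disjoint, avoid $0$ and accumulate at $0$ from the left. The orbit of $f(0^-)$ accumulates at $0$ without meeting it, so it is infinite. By continuity it is contained in $\omega(x)$ for every $x\in J$.
\end{proof}

\section{Proof of the theorems and Corollary \ref{coro}}

\begin{proof}[Proof of Theorem \ref{thA}]
Consider the family $f_{u,1}$, $0<u<1$. Wherever it unfolds a loop, it satisfies (L) with $s=k=1$, $p=-1$ and $W^u_+(p)=(-1,0)$. Its right branch $f_+(x)=2x^\beta-1$ does not depend on $u$ and satisfies $f_+(x)<x$ on $(0,1)$. So the family unfolds a loop at each of the parameters $f_+^{-i}(0)$, $i\geq1$, which tend to $1$. Let $u_1$ be one of them and let $J$ be an interval trapped by its loop.

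List the open intervals with rational ends as $O_1,O_2,\dots$, each one infinitely often. Suppose that $u_n$ has been chosen. Take $z\in O_n\cap W^s(0)\cap(-1,u_n)$ if this set is nonempty, and $z=0$ otherwise. Let $z'\in(-1,0)$ satisfy $f(z')=z$. For a small intersection number, there is an exit $I$ which is a small left neighborhood of $z'$. Lemma \ref{main} then gives $u_{n+1}$. In the first case the new loop visits $O_n$, and we keep this property.

By Lemma \ref{limit}, $J$ is wandering for the limit map $f=f_{u,1}$. At each step there are two choices of $u_{n+1}$ with disjoint balls. So there are uncountably many limits $u$, as close to $u_1$ as we wish.

The interval $(-1,u)$ is forward invariant, and every point of $[u,1)$ enters it under iteration of $f_+$. Define
$$
\Lambda=Cl(W^s(0)\cap(-1,u)).
$$
Every point of $W^s(0)\cap(-1,u)$ has a continuation for nearby parameters. By construction, then, the orbit of $u=f(0^-)$ meets every open set that meets $\Lambda$.

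We check by Singer's argument that all periodic orbits are repelling. Suppose that $f^n(x)=x$ and $Df^n(x)\leq1$, and let $H$ be the largest interval around $x$ on which $f^n$ is regular. By the minimum principle, $Df^n<1$ on one component of $H\setminus\{x\}$. The far end of that component is not $\pm1$, as these points are repelling, so it lies in $W^s(0)$. Hence the orbit of $0^+$ or of $0^-$ converges to the orbit of $x$. This is impossible, since the first is $\{-1\}$ and the second accumulates at $0$. It follows that an orbit which converges to a periodic orbit lands on it, and only countably many points have this behavior.

Call the components of $(-1,u)\setminus\Lambda$ {\em gaps}. The interior of $J$ lies in a gap, and $f$ maps each gap into a gap. No iterate $f^n$ maps a gap into itself. Otherwise every $f^n$-orbit in that gap would converge monotonically. Its limit would be a periodic point, because neither $0^+$ nor $0^-$ returns to $0$, and this contradicts the previous paragraph. So an orbit visits each gap at most once, and $\omega(x)\subset\Lambda$ for every $x$ in a gap.

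For the reverse inclusion we use a known surgery argument (compare \cite{b}). Let $L\ni x$ be a nondegenerate compact interval in a gap. Its iterates are pairwise disjoint. Suppose that they all miss some interval $(-\eta,0)$. Redefine $f$ on $(-\eta,0]$ so that it equals $2|x|^\beta-1$ near $0$, is smooth elsewhere, and has just one more critical point, a quadratic maximum. An interval map which is smooth outside finitely many critical points, near each of which it has the form $\pm|\phi|^\gamma+\mathrm{const}$ with $\gamma>1$ and $\phi$ a smooth local coordinate, has no wandering intervals \cite[Chapter IV]{ms}, \cite{sv}. So the iterates of $L$ converge to a periodic orbit of the new map. That orbit misses $(-\eta,0]$, hence it is a periodic orbit of $f$, which is again a contradiction.

Thus the iterates of $L$, whose lengths tend to zero, accumulate at $0$ from the left. Then $\omega(x)$ contains the orbit of $u$, and we conclude that $\omega(x)=\Lambda$. In particular, the orbit of $u$ is a dense subset of $\Lambda$. The orbit of $x$ never meets $\Lambda$, so $\Lambda$ has empty interior. Pulling back by $f_+$, we find that $W^s(0)$ is nowhere dense and that $\omega(x)=\Lambda$ for all $x\notin Cl(W^s(0))$; note that $\pm1\in Cl(W^s(0))$.

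Now take $z\in W^s(0)\cap(-1,u)$. Some iterate of $f$ maps small right neighborhoods of $z$ onto right neighborhoods of $-1$. The inverse iterates of the left branch shrink $(-1,u)$ to $-1$. So there are $z''\in(z,u)$ arbitrarily close to $z$ for which an inverse branch $S$ of an iterate of $f$ maps $(-1,u)$ onto $(z,z'')$. The points $S^i(z)$ belong to $W^s(0)$ and increase to a periodic point in $\Lambda\cap(z,z'')$. Therefore $\Lambda$ is perfect, hence a Cantor set, and periodic points are dense in it. Two such branches whose images have disjoint closures define a horseshoe. All its itineraries occur in $\Lambda$, since the branches preserve $\Lambda\cap(-1,u)$.

Taking $z=0$, we see that periodic points accumulate at $0$, which excludes a Cherry attractor. Finally, a renormalization interval $[p,r]$ would have $p=-1$, because $f(0^+)=-1$ is fixed. Then $r\geq u$. But $[u,1)$ contains no periodic point, so there is no such interval.
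\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
At step $n$ we have an analytic graph $\Gamma$ over the $u$-axis in the $(u,v)$-plane, and a point $P_n\in\Gamma$ at which $\Gamma$ unfolds a loop of period $q$ trapping $J$. Moreover, (L) holds with $k=q$ and $W^u_+(p)=(p,0)$. We start with $\Gamma=\{v=1\}$, $P_1=(0,1)$, $q=s=1$, $p=-1$ and any trapped interval $J$.

For parameters near $P_n$ write $g=f^q|[p,0)$, where $p$ now denotes the continuation of the repelling point. Whenever $g(0^-)\geq0$ we still have $g(x)>x$ on $(p,0)$. This holds near $p$ because $p$ is repelling, near $0$ by \eqref{psi}, and elsewhere by compactness. We reach $P_{n+1}$ in two moves.

\smallskip
{\em First move.} Take an intersection number $\delta<1/n$ and the exit $[-\delta,0)$. Lemma \ref{main} gives $P'\in\Gamma$ close to $P_n$, with $0<g(0^-)<1/n$, at which $\Gamma$ unfolds a loop of period $q'$ trapping $J$. By \eqref{itin} and the construction of $S_{m,t}$, just to the left of $0$ we have
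$$
f^{q'}=g^l\circ f^s\circ g\qquad\mbox{for some }l\geq1.
$$
Let $(e,0)$ be the largest interval on which $f^{q'}$ is regular. Then $e>-\delta$, because $g$ has a zero in $(-\delta,0)$. The limit $f^{q'}(e^+)$ is a negative point of the orbit of $0^+$. This orbit still misses $[-\delta,0)$, so $f^{q'}(e^+)<-\delta<e$. Since $f^{q'}(x)>x$ near $0$, the map $f^{q'}$ has a largest fixed point $p'$ in $(e,0)$. By the mean value theorem its derivative is at least $1$ somewhere on each side of $p'$. So $p'$ is repelling, by the minimum principle. Note also that $g(p')>0$, since $g$ has no zero in $(e,0)$.

\smallskip
{\em Second move.} For parameters near $P'$ the points $y_m=g^{-m}(p')$ decrease uniformly to $p$ as $m\to\infty$. We have $\partial_vf\leq0$ and $\partial_vf(0^+)=-1$, and all branches increase. Hence $\partial_vf^s(0^+)<0$, while repelling periodic points and their preimages have nonnegative derivative in $v$. In particular,
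$$
\partial_v(f^s(0^+)-p)<0\qquad\mbox{and}\qquad\partial_v(f^s(0^+)-y_m)<0.
$$
The function $f^s(0^+)-p$ vanishes on $\Gamma$. So, for large $m$, the equation $f^s(0^+)=y_m$ defines an analytic graph $\Gamma_m$ below $\Gamma$, and $\Gamma_m\to\Gamma$ uniformly near $P'$.

The function $f^{q'}(0^-)$ changes sign on $\Gamma$ at $P'$. It therefore changes sign on $\Gamma_m$ at points which tend to $P'$. Let $P_{n+1}$ be such a point, with $m$ large. Its loop traps $J$ by Lemma \ref{trap}. The graph $\Gamma_m$ satisfies (L) with $s'=s+mq$ and the point $p'$. The inequality $f^{q'}(x)>x$ on $(p',0)$ persists, for the reason given above for $g$. Thus the induction continues, and Lemma \ref{limit} makes $J$ wandering for the limit map.

\smallskip
{\em The renormalization intervals.} At $P_{n+1}$ we have $f^{s'}=g^m\circ f^s$ just to the right of $0$. This branch takes the values $p'/2$ and $g(p')/2$ at points $0<r_1<r_2$, which tend to $0$ as $m\to\infty$. So we may assume, and keep, the following open properties. The iterates $f^{q'}$ and $f^{s'}$ are regular on $[p',0)$ and $(0,r_2]$ respectively, where they are given by the formulas above, and
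$$
f^{s'}(r_1)<0,\qquad r_2<f^{s'}(r_2),\qquad r_2<g(p'),\qquad f^{q'}(0^-)<r_1,\qquad p'>-1/n.
$$
At the following step we keep $f^{q'}(0^-)>0$ and $f^{s'}(0^+)>p'$, both of which hold at $P_{n+2}$. For the limit map, then, $f^{s'}$ has a fixed point $r'\in(r_1,r_2)$, and the branches $f^{q'}|[p',0)$ and $f^{s'}|(0,r']$ take values in $[p',r']$.

Assume inductively that $g$ and $f^s$ form the first return map to an interval $[p,r]$; at the start this interval is $[-1,1]$. Since $r'<g(p')<g(0^-)$, we have $[p',r']\subset[p,r]$. Consider the intermediate images of $[p',0)$ and $(0,r']$ under this return map. One of them is $g([p',0))$, which lies to the right of $r'$. All the others lie in the intervals $g^{-i}([p',r'])$, $i\geq1$, which lie to the left of $p'$. Hence $f^{q'}$ and $f^{s'}$ form the first return map to $[p',r']$, and this is a renormalization interval contained in $(-1/n,1/n)$. Its ends are periodic, so there is no Cherry attractor. Finally $P_2\in(0,1)^2$, a property which we also keep.
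\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
We work with the family \eqref{circle} and its lifts $\tilde f_t=\tilde f_0+t$. Let $i/q$ be a fraction in lowest terms. The function $t\mapsto\tilde f_t^q(0)$ is an increasing homeomorphism of $\mathbb R$, so it equals $i$ at some $P_1$. There the rotation number is $i/q$, and the family unfolds a loop of period $q$. Choose an interval $J$ trapped by it.

At any loop of this family, the orbits of the points of $W^u_+(p)$ approach the orbit of $0$ from the left. So an exit always exists, and Lemma \ref{main} can be applied indefinitely. By Lemma \ref{limit}, $J$ is wandering for the limit map. The rotation number of that map is irrational, since otherwise all its omega-limit sets would be finite. Two choices at each step give uncountably many limits. They can be taken arbitrarily close to $P_1$, so by continuity their rotation numbers come arbitrarily close to $i/q$.
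\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
We have $W^s(\sigma)\cap\Sigma=W^s(0)\times[-1,1]$. A periodic point of the return map projects to a repelling periodic point $x$ of $f$, and its local unstable manifold projects onto a neighborhood of $x$ in $[-1,1]$. Since $\omega(x)\neq\Lambda$, Theorem \ref{thA} gives $x\in Cl(W^s(0))$. This proves the first assertion.

The points $(x,y)$ with $x\notin Cl(W^s(0))$ form an open and dense subset of $\Sigma$. For them $0\in\Lambda=\omega(x)$, so their omega-limit sets under the flow contain both $\sigma$ and regular points. A hyperbolic attractor which contains a singularity is reduced to it. Hence none of these points belongs to the basin of $\sigma$ or of a hyperbolic attractor.
\end{proof}

\end{document}
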